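\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\td}{\operatorname{trdeg}}

\title[Exponential points of finite rank]{Exponential points of finite rank and cases of Zilber's strong exponential closedness conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be an irreducible subvariety of $\CC^n\times\Gm^n$ in which the points $(z,e^z)$, with $z$ in a group of finite rank, are Zariski dense. We prove unconditionally that $V$ has larger dimension than its projection to $\Gm^n$, unless this projection is a point. The same holds on semiabelian varieties for finitely generated groups of logarithms of algebraic points. This solves a problem of Bays and extends a finiteness theorem of Mantova and Zannier to all dimensions. As an application, we show under Schanuel's conjecture that the exponential points of a perfectly rotund variety are generic outside a proper closed subset, except possibly for certain ruled varieties. The Zilber--Pink conjecture is not assumed.
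\end{abstract}

\maketitle

\section{Introduction}

Zilber \cite{Zi} conjectured that the complex exponential field is isomorphic to his pseudo-exponential field. This amounts to two assertions. The first is Schanuel's conjecture: \emph{if $z_1,\dots,z_n\in\CC$ are linearly independent over $\QQ$, then $\QQ(z_1,\dots,z_n,e^{z_1},\dots,e^{z_n})$ has transcendence degree at least $n$.} The second predicts that systems of exponential equations have generic solutions.

To state it, let $T=\Gm^n$ and let $V\subset\CC^n\times T$ be an irreducible variety, with coordinates $(z,w)$. A surjective homomorphism $q:T\to\Gm^s$ is given by an integer matrix of rank $s$, so it also acts on $z$. We write $q(V)$ for the Zariski closure of the image of $V$ in $\CC^s\times\Gm^s$. The variety $V$ is \emph{free} if neither $m\cdot z$ nor $w^m$ is constant on $V$ for any nonzero $m\in\ZZ^n$. It is \emph{rotund} if $\dim q(V)\ge s$ for all $q$. It is \emph{perfectly rotund} if it is free, $\dim V=n\ge1$, and $\dim q(V)>s$ whenever $0<s<n$. An \emph{exponential point} is a point of the form $(z,e^z)$.

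\begin{conjecture}[Zilber]
Let $V$ be free and rotund of dimension $n$.
\begin{enumerate}
\item[\rm (EAC)] The exponential points of $V$ are Zariski dense in $V$.
\item[\rm (SEAC)] For every finitely generated field $K$ over which $V$ is defined, some exponential point of $V$ is generic over $K$, i.e. has transcendence degree $n$ over $K$.
\end{enumerate}
\end{conjecture}

The essential case is that of perfectly rotund varieties; see \cite{BK}. Exponential points have been constructed for several classes of varieties, for example by Brownawell and Masser \cite{BM17}, Mantova and Masser \cite{MM}, and Gallinaro \cite{Ga}. Much less is known about passing from (EAC) to (SEAC), even under Schanuel's conjecture. The case $n=1$ was treated by Marker \cite{Mar} for curves over $\Qb$, and by Mantova and Zannier \cite{MZ} in general. D'Aquino, Fornasiero and Terzo \cite{DFT} treated some equations with iterated exponentials. For arbitrary $n$, Kirby and Zilber \cite{KZ} assume in addition the Zilber--Pink conjecture for tori. With the aim of avoiding this assumption, Bays \cite{Ba} recently isolated the following Diophantine statement and left it open.

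\begin{problem}[Bays]
Show that a perfectly rotund variety has non-dense intersection with every finitely generated subgroup of the graph of exponentiation in which the exponentials lie in a number field.
\end{problem}

The first purpose of this article is to solve this problem in a stronger form. We consider a semiabelian variety $G$ and a subgroup $\Lambda\subset\Lie G(\CC)$ of one of the following two types.
\begin{enumerate}
\item[(A)] $G$ is defined over $\Qb$, $\Lambda$ is finitely generated, and $\exp(\Lambda)\subset G(\Qb)$.
\item[(B)] $G=\Gm^n$, and $\Lambda\subset\CC^n$ is any subgroup of finite rank.
\end{enumerate}
We call $(\lambda,\exp\lambda)$, with $\lambda\in\Lambda$, a \emph{$\Lambda$-point}. In both cases, subvarieties of $\Lie G\times G$ may have arbitrary complex coefficients.

\begin{theorem}\label{nondense}
Let $(G,\Lambda)$ be of type {\rm(A)} or {\rm(B)}, with $G\ne0$. Let $V\subset\Lie G\times G$ be irreducible with $\dim V\le\dim G$. Assume that the projection of $V$ to $G$ lies in no translate of a proper algebraic subgroup. Then the $\Lambda$-points of $V$ are not Zariski dense in $V$.
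\end{theorem}

\begin{theorem}\label{finite}
Let $(G,\Lambda)$ be of type {\rm(A)} or {\rm(B)}. If a subvariety $V\subset\Lie G\times G$ has finite fibers over $G$, then $V$ contains only finitely many $\Lambda$-points.
\end{theorem}

For $G=\Gm$, Theorem \ref{finite} is the finiteness theorem of \cite{MZ}. Our second purpose is to apply Theorem \ref{nondense} to (SEAC). For a subvariety $X\subset T$, we denote by $X^{\rm oa}$ its non-anomalous locus, which is recalled in Section \ref{dioph}.

\begin{theorem}\label{generic}
Assume Schanuel's conjecture. Let $V\subset\CC^n\times T$ be perfectly rotund, and let $X$ be the Zariski closure of its projection to $T$. Suppose that one of the following holds.
\begin{enumerate}
\item[\rm(i)] The union of the lines $\ell\times\{w\}\subset V$, where $\ell\subset\CC^n$ has rational direction, is not Zariski dense in $V$.
\item[\rm(ii)] $V$ is defined over $\Qb$ and $X^{\rm oa}\ne\varnothing$.
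\end{enumerate}
Let $K$ be a finitely generated field over which $V$ is defined. Then there is a proper Zariski closed subset $Z\subset V$ such that every exponential point of $V\setminus Z$ is generic over $K$. In particular, {\rm(EAC)} for $V$ implies {\rm(SEAC)} for $V$.
\end{theorem}

\begin{remark}\mbox{}
\begin{enumerate}
\item Condition (i) holds if $X=T$, if the projection of $V$ to $\CC^n$ is a curve, or if $V=L\times X$ with $L$ linear. The condition $X^{\rm oa}\neq\varnothing$ holds if $X$ is a curve. Thus all perfectly rotund surfaces over $\Qb$ are covered.
\item According to \cite{Ba}, a solution of the Problem suffices to derive (SEAC) for all varieties from (EAC) and Schanuel's conjecture. We have not verified that reduction and do not use it. Our own deduction stops short of the full implication, since it leaves out certain ruled varieties; see Section \ref{ruled}.
\end{enumerate}
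\end{remark}

All three theorems rest on the following arithmetic counterpart of Ax's inequality.

\begin{theorem}\label{main}
Let $(G,\Lambda)$ be of type {\rm(A)} or {\rm(B)}. Let $V\subset\Lie G\times G$ be an irreducible variety whose $\Lambda$-points are Zariski dense, and let $X$ be the Zariski closure of its projection to $G$. Then $X$ is a translate of a semiabelian subvariety, and either $X$ is a point or
\[
\dim V\ge\dim X+1.
\]
\end{theorem}

The inequality is sharp for every $n$. Indeed, the variety defined by $z_{j+1}=w_j\log2$, $1\le j<n$, has dimension $n+1$, and its exponential points with $z=(m,2^m,2^{2^m},\dots)\log2$, $m\ge1$, are Zariski dense.

The assertion about $X$ is the Mordell--Lang theorem. The new content is that $\log w$ cannot agree with an algebraic function of $w$ on a Zariski dense set of such points. A direct comparison of heights does not show this, because $\log w$ may contain an arbitrarily large multiple of $2\pi i$. To explain the proof, suppose that $w=2^a3^b$ and $z=a\log2+b\log3+2\pi ic$ with $a,b,c\in\ZZ^n$. If $z$ is an algebraic function of $w$, then differentiation and Baker's theorem show that $a$, $b$ and $c$ are separately algebraic functions of $w$. Hence so is the \emph{$p$-adic} logarithm $a\log_p2+b\log_p3$, which does not involve $c$. By Skolem's method, our points lie on finitely many $p$-adic analytic sets. One of these is Zariski dense, and this contradicts Ax's theorem.

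The use of $p$-adic interpolation goes back to Skolem and Chabauty. It was recently combined with Ax's theorem by Yao \cite{Ya} in the study of common zeros of exponential polynomials. The plan of reducing type (B) to algebraic exponentials is due to Mantova \cite{MZ} and Bays \cite{Ba}; we include a proof of the form we need.

Section \ref{prelim} collects the results that we quote. In Section \ref{logs} we prove three lemmas on logarithms of algebraic points. Theorem \ref{main} is proved in Section \ref{proofmain}, and the other theorems in Section \ref{others}.

\section{Preliminaries}\label{prelim}

\subsection{Transcendence theory}
We need two forms of Ax's theorem. The first is \cite[Theorem 3]{Ax1}; for the second see \cite{Ax2} and \cite[Theorem 3.8]{Ki}.

\begin{theorem}[Ax]\label{ax}
Let $C$ be an algebraically closed field of characteristic zero.
\begin{enumerate}
\item[\rm(a)] Let $F$ be a field with derivations $\partial_1,\dots,\partial_d$ whose common field of constants is $C$. Let $\zeta_j\in F$ and $w_j\in F^*$, $1\le j\le s$, satisfy $\partial_lw_j=w_j\partial_l\zeta_j$ for all $l,j$. If no nontrivial monomial in the $w_j$ lies in $C$, then
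\[
\td_CC(\zeta,w)\ge s+\operatorname{rank}(\partial_l\zeta_j).
\]
\item[\rm(b)] Let $H\ne0$ be a semiabelian variety over $C$, and let $\xi\in\Lie H\otimes C[[s_1,\dots,s_d]]$ have zero constant term. If $\exp\xi$ lies in no proper algebraic subgroup of $H$, then $\td_CC(\xi,\exp\xi)\ge\dim H+1$.
\end{enumerate}
\end{theorem}

The next statement is the analytic subgroup theorem. For tori it is Baker's theorem on linear forms in logarithms.

\begin{theorem}[W\"ustholz \cite{Wu}]\label{wust}
Let $G$ be a commutative algebraic group over $\Qb$ and let $\mathfrak h\subset\Lie G$ be a $\Qb$-subspace. If $\ell\in\mathfrak h\otimes\CC$ and $\exp\ell\in G(\Qb)$, then there is a connected algebraic subgroup $B\subset G$, defined over $\Qb$, with $\Lie B\subset\mathfrak h$ and $\ell\in\Lie B(\CC)$.
\end{theorem}

\subsection{Diophantine geometry}\label{dioph}
The Mordell--Lang theorem is due to Laurent \cite{La} for tori, and to Faltings, Vojta and McQuillan \cite{Mc} in general.

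\begin{theorem}\label{ML}
If an irreducible subvariety of a complex semiabelian variety has Zariski dense intersection with a subgroup of finite rank, then it is a translate of a semiabelian subvariety.
\end{theorem}

\begin{theorem}[Evertse--Schlickewei--Schmidt \cite{ESS}]\label{ESS}
Let $a_1,\dots,a_N\in\CC^*$, and let $\Gamma\subset\CC^*$ be a subgroup of finite rank. The number of solutions of $a_1x_1+\dots+a_Nx_N=1$ in $\Gamma^N$ with no vanishing subsum is bounded in terms of $N$ and the rank of $\Gamma$ only.
\end{theorem}

\begin{theorem}[Brownawell--Masser \cite{BM86}]\label{BM}
Let $u_1,\dots,u_N$ be nonzero rational functions on a smooth projective curve of genus $g$ over an algebraically closed field of characteristic zero, with all zeros and poles in a finite set $S$. If $u_1+\dots+u_N=0$ and no proper subsum vanishes, then the degrees of the ratios $u_i/u_j$ are bounded in terms of $N$, $g$ and $|S|$ only.
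\end{theorem}

Let $X\subset T$ be irreducible. An irreducible subvariety $Y\subset X$ of positive dimension is \emph{anomalous} if it lies in a translate of a subtorus $H$ with $\dim Y>\dim X+\dim H-n$. The complement $X^{\rm oa}$ of the union of all anomalous subvarieties is Zariski open in $X$, by Bombieri, Masser and Zannier \cite{BMZ}. Let $T^{[s]}$ be the union of the algebraic subgroups of codimension at least $s$. The following result is needed only for case (ii) of Theorem \ref{generic}.

\begin{theorem}[Habegger \cite{Ha}]\label{hab}
If $X$ is defined over $\Qb$, then the Weil height is bounded on $X^{\rm oa}(\Qb)\cap T^{[\dim X]}$, and $X^{\rm oa}(\Qb)\cap T^{[\dim X+1]}$ is finite.
\end{theorem}

\section{Logarithms of algebraic points}\label{logs}

In this section $G$ is a semiabelian variety over $\Qb$, written additively. We fix $\ell_1,\dots,\ell_r\in\Lie G(\CC)$ such that the points $P_j=\exp\ell_j$ are algebraic. We write $x\cdot\ell=\sum x_j\ell_j$, and $m\cdot P=\sum m_jP_j$ for $m\in\ZZ^r$. Put
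\[
N=\{x\in\Qb^{\,r}:x\cdot\ell=0\}.
\]

\begin{lemma}\label{separate}
Let $\mathcal V\subset\mathbb A^r\times G$ be an irreducible variety over $\Qb$, let $x=(x_1,\dots,x_r)$ be its first $r$ coordinate functions, and let $X$ be the Zariski closure of its projection to $G$. Suppose that the coordinates of $x\cdot\ell$, as elements of $\CC(\mathcal V)$, are algebraic over $\CC(X)$. Then $\psi(x)$ is algebraic over $\Qb(X)$ for every linear form $\psi$ on $\Qb^{\,r}$ that vanishes on $N$.
\end{lemma}

\begin{proof}
Let $F=\Qb(\mathcal V)$, and let $D$ be a derivation of $F$ over $\Qb(X)$. Since $\CC(\mathcal V)$ is the fraction field of $F\otimes_{\Qb}\CC$, the derivation $D$ extends to a derivation of $\CC(\mathcal V)$ over $\CC(X)$. The extension kills $x\cdot\ell$ by hypothesis, so
\[
\sum_{j=1}^rDx_j\otimes\ell_j=0\quad\text{in }F\otimes_{\Qb}\Lie G(\CC).
\]
Tensoring the exact sequence $0\to N\to\Qb^{\,r}\to\Lie G(\CC)$ with $F$, we find that $(Dx_1,\dots,Dx_r)\in F\otimes N$. Hence $D\psi(x)=0$. This holds for every $D$, and the characteristic is zero, so $\psi(x)$ is algebraic over $\Qb(X)$.
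\end{proof}

Next we introduce $p$-adic logarithms. Let $k$ be a number field over which $G$, the $P_j$ and an affine open neighborhood $U$ of $0\in G$ are defined. Choose a finite place $v$ of $k$ at which $G$ extends to a smooth group scheme and all $P_j$ are integral. This excludes only finitely many places. Fix an embedding $\Qb\subset\CC_p$ inducing $v$.

The formal exponential of $G$ converges on a sufficiently small closed polydisc $\mathfrak b\subset\Lie G(\CC_p)$ about $0$. There it defines an injective analytic homomorphism $\exp_p:\mathfrak b\to G(\CC_p)$ with values in $U$, and it maps $\mathfrak b\cap\Lie G(k_v)$ onto an open subgroup of $G(k_v)$. The $P_j$ lie in a compact subgroup of $G(k_v)$. Hence there are an integer $e\ge1$ and $u_1,\dots,u_r\in\mathfrak b$ with
\begin{equation}\label{defu}
eP_j=\exp_p(u_j),\qquad1\le j\le r.
\end{equation}

\begin{lemma}\label{compare}
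We have $x\cdot u=0$ for every $x\in N$.
\end{lemma}

\begin{proof}
Let $\mathfrak h\subset\Lie G^r$ be the $\Qb$-subspace of all $(\xi_1,\dots,\xi_r)$ such that $x\cdot\xi=0$ for every $x\in N$. Then $\ell\in\mathfrak h\otimes\CC$. Theorem \ref{wust} gives a connected algebraic subgroup $B\subset G^r$ with $\Lie B\subset\mathfrak h$ and $\ell\in\Lie B(\CC)$. In particular $(P_1,\dots,P_r)\in B(\Qb)$.

By \eqref{defu}, the points $\exp_p(p^\nu u)$ lie in $B$, and they tend to $0$ as $\nu\to\infty$. The exponential of $B$ is the restriction of that of $G^r$ and is a local isomorphism at $0$. Therefore $p^\nu u\in\Lie B(\CC_p)$ for large $\nu$, and so $u\in\mathfrak h\otimes\CC_p$.
\end{proof}

\begin{lemma}\label{skolem}
Let $\mathcal V\subset\mathbb A^r\times G$ be an irreducible variety over $\Qb$ in which the points of the form $(m,m\cdot P)$, $m\in\ZZ^r$, are Zariski dense. Then there are $x^0\in\CC_p^r$, $g^0\in G(\CC_p)$, an integer $d\ge0$, and $\tau\in\CC_p[[s_1,\dots,s_d]]^r$ with zero constant term, such that
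\begin{equation}\label{formalpoint}
\bigl(x^0+e\tau,\ g^0+\exp(\tau\cdot u)\bigr)
\end{equation}
is a generic point of $\mathcal V$ over $\CC_p$.
\end{lemma}

\begin{proof}
Since $\mathcal V$ is irreducible, the points with $m$ in a single residue class $m_0+e\ZZ^r$ are already dense. They are algebraic points, so they remain dense over $\CC_p$. Let $\Sigma$ be the set of $t\in\ZZ^r$ such that $m=m_0+et$ gives a point of $\mathcal V$. By \eqref{defu} this point is
\[
\Phi(t)=\bigl(m_0+et,\ m_0\cdot P+\exp_p(t\cdot u)\bigr).
\]
This formula defines an analytic map from the closed unit polydisc to the affine variety $U'=\mathbb A^r\times(m_0\cdot P+U)$. It therefore gives a homomorphism
\[
\Phi^*:\CC_p[U']\longrightarrow R=\CC_p\langle t_1,\dots,t_r\rangle
\]
to the Tate algebra.

Let $I\subset R$ be the ideal of series vanishing on $\Sigma$. As $R$ is Noetherian, there are finitely many minimal primes over $I$, and each point of $\Sigma$ is a zero of one of them. Hence for one such prime $\mathfrak p$, the set $\Sigma'$ of its zeros in $\Sigma$ has Zariski dense image in $\mathcal V$.

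If $f\in\CC_p[U']$ vanishes on $\mathcal V\cap U'$, then $\Phi^*f\in I\subset\mathfrak p$. Conversely, if $\Phi^*f\in\mathfrak p$, then $f$ vanishes on $\Phi(\Sigma')$, and hence on $\mathcal V\cap U'$. So $\Phi^*$ embeds the coordinate ring of $\mathcal V\cap U'$ in $R/\mathfrak p$.

By Noether normalization, the domain $R/\mathfrak p$ is finite over a Tate algebra in $d$ variables. In characteristic zero this extension is generically \'etale, so $R/\mathfrak p$ is regular at some maximal ideal. This ideal corresponds to a point $t^0$ of the polydisc. Completion at it embeds $R/\mathfrak p$ in $\CC_p[[s_1,\dots,s_d]]$. Write $t^0+\tau$ for the image of $t$. The map $R\to\CC_p[[s_1,\dots,s_d]]$ factors through the completion of $R$ at $t^0$, so it is Taylor expansion at $t^0$ followed by the substitution $t-t^0=\tau$. Since $\exp_p$ is a homomorphism, it carries $\Phi(t)$ to \eqref{formalpoint}, where $(x^0,g^0)=\Phi(t^0)$.
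\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofmain}

By Theorem \ref{ML}, $X$ is a translate of a semiabelian subvariety $H$. We suppose that
\begin{equation}\label{equal}
\dim V=\dim X\ge1
\end{equation}
and derive a contradiction.

\subsection{Pairs of type (A)}
Let $\ell_1,\dots,\ell_r$ generate $\Lambda$, and use the notation of Section \ref{logs}. Consider the Zariski closure in $\mathbb A^r\times G$ of the set of points $(m,m\cdot P)$, $m\in\ZZ^r$, such that $(m\cdot\ell,m\cdot P)\in V$. It is defined over $\Qb$, and the map $(x,g)\mapsto(x\cdot\ell,g)$ sends it onto a dense subset of $V$. Choose an irreducible component $\mathcal V$ with dense image in $V$. The points $(m,m\cdot P)$ on $\mathcal V$ are dense in it, and $\mathcal V$ dominates $X$. In particular $X$ and $H$ are defined over $\Qb$.

By \eqref{equal}, the coordinates of $x\cdot\ell$ are algebraic over $\CC(X)$. Hence, by Lemma \ref{separate}, $\psi(x)$ is algebraic over $\Qb(X)$ for every $\Qb$-linear form $\psi$ vanishing on $N$. By Lemma \ref{compare}, the coordinates of the linear map $x\mapsto x\cdot u$ are $\CC_p$-linear combinations of such forms. Therefore the coordinates of $x\cdot u$, as elements of $\CC_p(\mathcal V)$, are algebraic over $\CC_p(X)$.

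Now take the generic point \eqref{formalpoint} given by Lemma \ref{skolem}, and put $\xi=\tau\cdot u$. At this point $x\cdot u=x^0\cdot u+e\xi$. So $\xi$ is algebraic over $\CC_p(\exp\xi)$. Setting the variables $s_j$ equal to zero shows that $g^0\in X$, so $X=g^0+H$. Thus $\exp\xi$ is a generic point of $H$, and $\xi$ takes values in $\Lie H$. It follows that
\[
\td_{\CC_p}\CC_p(\xi,\exp\xi)=\dim H.
\]
Since $H\ne0$, this contradicts Theorem \ref{ax}(b).\qed

\subsection{Pairs of type (B)}
We may assume that $\Lambda=A^n$, where $A\subset\CC$ is a $\QQ$-vector space with a finite basis $b_1=2\pi i,b_2,\dots,b_h$. Among all counterexamples \eqref{equal}, for all $n$, choose one with $\dim X$ minimal.

\smallskip
\noindent\emph{Step 1. No nontrivial subtorus $S\subset T$, acting on $w$ alone, preserves $V$.}
Suppose that $S$ does, and let $q:T\to T/S$ be the quotient. The exponential points with additive coordinates in $A$ are dense in $q(V)$, and
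\[
\dim q(V)\le\dim V-\dim S=\dim X-\dim S=\dim q(X).
\]
By minimality $q(X)$ is a point. Then $\dim V=\dim S$, so $V$ is a single orbit $\{z_0\}\times X$. It contains at most one exponential point, which is a contradiction.

\smallskip
\noindent\emph{Step 2. Nondegenerate equations.}
Let $k\subset\CC$ be a finitely generated field of definition for $V$ that contains all $b_j$ and $e^{b_j}$. Let $\Gamma_0$ be the group generated by the $e^{b_j}$. Since $2\pi i\in A$, the group $\Gamma=\exp(A)$ consists of all roots of elements of $\Gamma_0$. So $\Gamma$ has finite rank, lies in $\bar k$, and is stable under $\operatorname{Gal}(\bar k/k)$.

As $\bar k$ is countable, there is a sequence of $\Lambda$-points $(z_i,w_i)\in V$ of which every proper closed subset defined over $\bar k$ contains only finitely many terms. Every infinite subsequence is then Zariski dense in $V$.

Take finitely many generators $f=\sum_mc_m(z)w^m\in k[z,w^{\pm1}]$ of the ideal of $V$. For each $f$ and $i$, split the vanishing sum $f(z_i,w_i)$ into minimal vanishing subsums. After passing to a subsequence, the splittings do not depend on $i$. Each resulting block
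\begin{equation}\label{block}
\sum_{m\in J}c_m(z)w^m
\end{equation}
vanishes on $V$, and the blocks together define $V$. Let $M\subset\ZZ^n$ be generated by the differences $m-m'$, with $m$ and $m'$ in a common block. A subtorus on which $M$ is trivial multiplies each block by a character, and so preserves $V$. By Step 1, $M$ has finite index in $\ZZ^n$.

\smallskip
\noindent\emph{Step 3. The $z_i$ lie in a finitely generated group.}
Consider a block with $|J|\ge2$, and fix $m'\in J$. Evaluating \eqref{block} at $(z_i,w_i)$ and dividing by the term of index $m'$, we see that $(w_i^{m-m'})_{m\ne m'}$ is a solution, without vanishing subsums, of a linear equation with coefficients in $k^*$. Its conjugates over $k$ are solutions of the same kind and have coordinates in $\Gamma$. By Theorem \ref{ESS}, their number is bounded independently of $i$. Since $M$ has finite index, the degrees $[k(w_i):k]$ are bounded.

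Let $\gamma$ be a coordinate of $w_i$, of degree $d$ over $k$. The conjugates of $\gamma$ differ from it by roots of unity. Hence its norm is $\zeta\gamma^d\in\Gamma\cap k^*$, where $\zeta\in k(\gamma)$ is a root of unity. Only finitely many roots of unity have bounded degree over $k$. Moreover, $\Gamma\cap k^*$ is finitely generated. Indeed, it lies in the unit group of any normal finitely generated ring that contains $\Gamma_0$ and has fraction field $k$, and this unit group is finitely generated by Roquette's theorem. Thus $\Gamma_0$ has finite index in $\Gamma\cap k^*$.

Consequently there is an integer $D\ge1$ with $w_i^D\in\Gamma_0^n$ for all $i$. Since $b_1=2\pi i$, this gives
\[
z_i\in\Lambda':=D^{-1}(\ZZ b_1+\dots+\ZZ b_h)^n.
\]
We enlarge $k$ so that $\exp(\Lambda')\subset T(k)$.

\smallskip
\noindent\emph{Step 4. Along a subsequence, $w_i/w_1\in T(\Qb)$.}
This is clear if $k$ is a number field. Otherwise let $t_1,\dots,t_\nu$ be a transcendence basis of $k$, and let $C_j\subset\CC$ be the algebraic closure of $\QQ(t_l:l\ne j)$. For each $j$, the compositum $kC_j$ is the function field of a curve over $C_j$.

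The values $c_m(z_i)$ lie in a fixed finite-dimensional $\QQ$-subspace of $k$, so they have bounded degree as functions on this curve. The zeros and poles of the coordinates of the $w_i$ lie in a fixed finite set, by Step 3. Theorem \ref{BM}, applied to the blocks \eqref{block}, now bounds the degrees of the functions $w_i^{m-m'}$. So these functions have only finitely many possible divisors.

Passing to a subsequence and renumbering, we obtain $(w_i/w_1)^m\in C_j$ for all $m\in M$, all $i$ and all $j$. As $M$ has finite index and $\bigcap_jC_j=\Qb$, the claim follows.

\smallskip
Finally, let $\Lambda_0=\{\lambda\in\Lambda':e^\lambda\in T(\Qb)\}$. The pair $(T,\Lambda_0)$ is of type (A). The $\Lambda_0$-points $(z_i-z_1,w_i/w_1)$ are dense in a translate of $V$, and this translate satisfies \eqref{equal}. This contradicts the case already proved.\qed

\section{Proofs of Theorems \ref{nondense}, \ref{finite} and \ref{generic}}\label{others}

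\subsection{Proofs of Theorems \ref{nondense} and \ref{finite}}

\begin{proof}[Proof of Theorem \ref{nondense}]
If the $\Lambda$-points were dense, Theorem \ref{main} and the hypothesis on the projection would give $X=G$ and $\dim V\ge\dim G+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
Let $V'$ be an irreducible component of the Zariski closure of the set of $\Lambda$-points of $V$. It has the same dimension as its projection to $G$. By Theorem \ref{main} this dimension is zero.
\end{proof}

\subsection{A geometric proposition}
The following is a variant of the horizontal weak Zilber--Pink theorem used in \cite{KZ} and \cite{BK}. We deduce it directly from Ax's theorem.

\begin{proposition}\label{geom}
Let $V\subset\CC^n\times T$ be perfectly rotund. There is a proper closed subset $Z_0\subset V$ with the following property. Let $H\ne T$ be a subtorus, and let $Y\subset V$ be an irreducible subvariety contained in a translate of $\Lie H\times H$. If $\dim Y\ge\dim H$ and $Y\not\subset Z_0$, then $w$ is constant on $Y$.
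\end{proposition}

\begin{proof}
Let $k$ be a countable algebraically closed field of definition for $V$. If the assertion fails, there is a sequence of such pairs $(H_i,Y_i)$, with $w$ nonconstant on $Y_i$, such that each proper closed subset of $V$ defined over $k$ contains only finitely many $Y_i$. We may assume that $r=\dim H_i$ and $d=\dim Y_i\ge r$ do not depend on $i$.

Let $F_i$ be the field of meromorphic germs on $Y_i$ at a smooth point $y_i$, with the derivations $\partial_1,\dots,\partial_d$ given by local coordinates. It contains the coordinates of $z$, of $w$, and of the branch $\zeta=\log(w/w(y_i))$ that vanishes at $y_i$. Both $\zeta$ and $z-z(y_i)$ take values in $\Lie H_i$.

Let $F$ be a nonprincipal ultraproduct of the $F_i$. Its field of constants $C$ is the corresponding ultrapower of $\CC$. We keep the names $z,w,\zeta$ for the resulting tuples in $F$. The point $x=(z,w)$ is generic in $V$ over $k$.

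The group $\{m\in\ZZ^n:w^m\in C\}$ is saturated. After a monomial change of coordinates, we may assume that $w_{s+1},\dots,w_n\in C$ and that no nontrivial monomial in $w_1,\dots,w_s$ lies in $C$. Here $s\ge1$, because $w$ is nonconstant on each $Y_i$. We have $\zeta_j=0$ for $j>s$. Let $q$ be the projection to the last $n-s$ coordinates, and let $t$ be the value of $\dim(\Lie H_i\cap\ker q)$ for almost all $i$. Then
\begin{equation}\label{linear}
\td_CC(\zeta)\le t,\qquad\td_CC(q(x))\le r-t.
\end{equation}

Let $\rho$ be the rank of the Jacobian matrix of $w$. Theorem \ref{ax}(a) and \eqref{linear} give $\td_CC(w)\ge s+\rho-t$. The Jacobian matrix of $(z,w)$ has rank $d$. So there are $d-\rho$ linear combinations of the $\partial_l$ that kill $w$ and are linearly independent on $z$. Hence $\td_{C(w)}C(x)\ge d-\rho$. Using \eqref{linear} again, we obtain
\begin{equation}\label{fiber}
\td_{C(q(x))}C(x)\ge(s+d-t)-(r-t)\ge s.
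\end{equation}

If $s<n$, perfect rotundity gives $\td_{k(q(x))}k(x)=n-\dim q(V)<s$, contrary to \eqref{fiber}. If $s=n$, then \eqref{fiber} says that $x$ is generic in $V$ over $C$. For each $i$ there is an equation $m_i\cdot z=c_i$, with $0\ne m_i\in\ZZ^n$, that holds on $Y_i$. The ultraproduct of these equations has coefficients in $C$ and holds at $x$, so it holds on all of $V(C)$. By \L o\'s's theorem, $m_i\cdot z$ is constant on $V$ for almost all $i$. This contradicts freeness.
\end{proof}

\subsection{Proof of Theorem \ref{generic}}
For a finite-dimensional $\QQ$-subspace $A\subset\CC$, let $k_A$ be the algebraic closure of $\QQ(A,\exp A)$, and put $\delta(A)=\td_\QQ k_A-\dim A$. Call $A$ \emph{self-sufficient} if $\delta(B)\ge\delta(A)$ for every finite-dimensional $B\supset A$.

Schanuel's conjecture says that $\delta\ge0$. Hence the zero space is self-sufficient. Also, every finitely generated field lies in $k_A$ for some self-sufficient $A$: choose $A$ with $\delta(A)$ minimal among the spaces containing a given finite set of generators.

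\begin{lemma}\label{dichotomy}
Let $A$ be self-sufficient, and let $V$ be perfectly rotund and defined over $k_A$. For an exponential point $x=(z,w)\in V$, let $H$ be the subtorus defined by the characters $m\in\ZZ^n$ with $m\cdot z\in A$. Then
\begin{equation}\label{strong}
\td_{k_A}k_A(x)\ge\dim H.
\end{equation}
Moreover, there is a proper closed subset $Z_A\subset V$ such that, if $x\notin Z_A$ and $x$ is not generic over $k_A$, then
\begin{equation}\label{ruling}
0<\dim H<n,\qquad w\in T(k_A),\qquad(z+\Lie H)\times\{w\}\subset V.
\end{equation}
\end{lemma}

\begin{proof}
Let $B$ be the span of $A$ and the coordinates of $z$. Then $\dim H=\dim B-\dim A$, so \eqref{strong} is the inequality $\delta(B)\ge\delta(A)$.

Let $Z_A$ be the union of the set $Z_0$ from Proposition \ref{geom} and the Zariski closure of the set of $A^n$-points of $V$. By Theorem \ref{nondense}, for type (B), we have $Z_A\ne V$. Let $x\notin Z_A$ be non-generic. Then $H$ is nontrivial because $z\notin A^n$, and $H\ne T$ by \eqref{strong}.

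Let $Y$ be the smallest subvariety over $k_A$ that contains $x$. The set $(z+\Lie H)\times wH$ is defined over $k_A$, so it contains $Y$. By \eqref{strong} and Proposition \ref{geom}, $w$ is constant on $Y$. Thus $w\in T(k_A)$, and a comparison of dimensions gives $Y=(z+\Lie H)\times\{w\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
Choose a self-sufficient $A$ with $K\subset k_A$. It suffices to obtain genericity over $k_A$.

Suppose that (i) holds. A point satisfying \eqref{ruling} lies on a line $\ell\times\{w\}\subset V$ with rational direction. So we may take for $Z$ the union of $Z_A$ and the Zariski closure of all these lines.

Suppose that (ii) holds. We first show that the exponential points which are not generic over $\Qb$ are not dense. Put $c=n-\dim X$. Let $X'\subset X^{\rm oa}$ be a dense open subset, defined over $\Qb$, over which the fibers $V_w\subset\CC^n$ have dimension $c$. By Lemma \ref{dichotomy} for the zero space, we need only consider points $(z,w)$ with
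\[
w\in X'(\Qb)\cap H,\qquad z\in\Lie H\subset V_w,\qquad0<\dim H<n.
\]
For these $\dim H\le c$.

If $\dim H<c$, then $w\in T^{[\dim X+1]}$. By Theorem \ref{hab}, $w$ belongs to a finite set. Since $\dim X\ge1$ by freeness, these points are not dense in $V$.

If $\dim H=c$, then $w$ has bounded height by Theorem \ref{hab}. The pairs $(w,L)$, with $w\in X'$ and $L\subset V_w$ a linear subspace of dimension $c$, form a closed subset of $X'\times\operatorname{Gr}(c,n)$ defined over $\Qb$. This set has finite fibers over $X'$, because each such $L$ is a component of $V_w$. Hence $\Lie H$ has bounded height. It is a rational point of the Grassmannian, so only finitely many $H$ occur. Fix one, and let $q:T\to T/H$ be the quotient. Our point lies on a component of dimension at least $\dim H$ of a fiber of $V\to q(V)$. The generic fiber has dimension $n-\dim q(V)<\dim H$. So these points are not dense either.

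It remains to consider an exponential point $x$ that is generic over $\Qb$. Let $H$ now be the subtorus attached to $x$ and $A$ in Lemma \ref{dichotomy}, and let $q:T\to T/H$ be the quotient. The point $q(x)$ has coordinates in $k_A$. If $0<\dim H<n$, then
\[
\td_{k_A}k_A(x)\le\td_{\Qb(q(x))}\Qb(x)=n-\dim q(V)<\dim H,
\]
contrary to \eqref{strong}. If $H$ is trivial, then $x$ is an $A^n$-point, and these are not dense by Theorem \ref{nondense}. If $H=T$, then $x$ is generic over $k_A$ by \eqref{strong}.
\end{proof}

\subsection{Remark on ruled varieties}\label{ruled}
Lemma \ref{dichotomy} applies to every perfectly rotund variety. Thus, under Schanuel's conjecture, the only remaining obstruction to passing from (EAC) to (SEAC) for such a variety is a dense family of linear subspaces as in \eqref{ruling}. We do not know how to exclude such a family in general.

For example, let $E\subset\Gm^3$ be a curve that lies in no translate of a proper subtorus. Let $V$ be the product of $E\times E$ with the cone of linearly dependent pairs in $\CC^3\times\CC^3$. If $y\in E$ and $y^m\in E$ for an integer $m\ge2$, then $(\log y,m\log y,y,y^m)$ is a non-generic exponential point of $V$. Whether there can be infinitely many such $y$ is a question of Levin on unlikely intersections, which was partially answered by Bays and Habegger \cite{BH}. These points need not lie in a group of finite rank, so Theorem \ref{main} gives no information about them.

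\end{document}
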